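\documentclass[11pt]{article}
\usepackage{a4,amsthm,amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\mF}{\mathbb{F}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mT}{\mathbb{T}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\eps}{\varepsilon}

\title{Contractions and fast Fourier transforms on finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Fourier transform on any finite solvable group $G$ can be computed with
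$O(|G|\log|G|)$ arithmetic operations, which is optimal for circuits with bounded coefficients.
The same bound holds whenever the non-abelian composition factors of $G$ are all of the form
$\PSL_2(q)$, and in particular for $\SL_2(q)$. For an arbitrary finite group we lose only a factor
polynomial in the minimal permutation degrees of the other non-abelian composition factors.
The algorithm extends the contractions that Evseev introduced for characters of algebra groups.
\end{abstract}

\section{Introduction}\label{intro}

This paper concerns the number of operations needed to evaluate the Fourier transform on a finite
group $G$. Choose one matrix representation $\theta$, of degree $d_\theta$, from each equivalence
class of irreducible representations of $G$. The corresponding \emph{Fourier transform} is the
algebra isomorphism
$$
\mC G\longrightarrow\bigoplus_\theta \Mat_{d_\theta}(\mC),\qquad
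\sum_g a(g)g\longmapsto\Big(\sum_g a(g)\theta(g)\Big)_\theta .
$$
A \emph{linear circuit} is a sequence of gates, each of which computes $\alpha x+\beta y$, where
$\alpha,\beta\in\mC$ are constants and $x,y$ are inputs or values of earlier gates. It is
\emph{bounded} if $|\alpha|,|\beta|\le1$ at every gate. Let $L(G)$ be the least number of gates in
a linear circuit computing some Fourier transform on $G$. Up to a constant factor this is the usual
measure of complexity (see~\cite{BCS}, Chapter~13). Define $L_1(G)\ge L(G)$ in the same way using
bounded circuits. The classical fast Fourier transform gives $L(G)=O(|G|\log|G|)$ for abelian
groups, and the central question of the subject is whether something similar holds in general.

\begin{conj}[see \cite{MRsurvey}]\label{conj}
There is a constant $c$ such that $L(G)=O(|G|\log^c|G|)$ for all finite groups $G$.
\end{conj}

Clausen~\cite{Clausen} proved a bound of this form for symmetric groups. Maslen and
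Rockmore~\cite{MR} obtained bounds $q^{O(n)}|G|$ for classical groups of rank $n$ over $\mF_q$.
Among solvable groups, the main positive result dates from 1991.

\begin{thm}[Baum \cite{Baum}]\label{baum}
If $G$ is supersolvable, then $L(G)=O(|G|\log|G|)$.
\end{thm}

Baum's proof uses monomial representations, which a solvable group need not possess in sufficient
supply. For solvable groups in general, Beth~\cite{Beth} proved the bound $O(|G|^{3/2})$, and Hsu
and Umans~\cite{HU} the bound $O_\eps(|G|^{\omega/2+\eps})$, where $\omega$ is the exponent of
matrix multiplication. The latter was then extended to all groups.

\begin{thm}[Umans \cite{Umans}]\label{umans}
For every finite group $G$ and every $\eps>0$, we have $L(G)=O_\eps(|G|^{\omega/2+\eps})$.
\end{thm}

Another well-known test case is $\SL_2(q)$, whose order is about $q^3$. Here the bound
$O(q^4\log q)$ of Lafferty and Rockmore~\cite{LR} was lowered to $O_\eps(q^{3\omega/2+\eps})$
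in~\cite{HU}. Theorem~\ref{umans} is the best bound known to us both for solvable groups and for
$\SL_2(q)$. It would not give Conjecture~\ref{conj} for either family even if $\omega=2$.
Our first result settles the solvable case.

\begin{thm}\label{solv}
For every finite solvable group $G$,
$$
\tfrac14\,|G|\log|G|\ \le\ L_1(G)\ \le\ 93\,|G|\log|G|.
$$
\end{thm}

Only the upper bound is new: the lower bound holds for all groups and is due to Baum and
Clausen~\cite{BC}. To treat groups that are not solvable, we need two parameters.

\begin{defi}
For a non-abelian finite simple group $S$, let $P(S)$ be the least index of a proper subgroup of
$S$. For a finite group $G$, let $\mu(G)$ and $s(G)$ be the largest values of $P(S)$ and $|S|$
respectively, where $S$ runs over the non-abelian composition factors of $G$ that are not
isomorphic to any $\PSL_2(q)$. If there are no such factors, put $\mu(G)=s(G)=1$.
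\end{defi}

\begin{thm}\label{general}
There is a constant $c$ such that, for every finite group $G$ and every $\eps>0$,
$$
L_1(G)=O\big(\mu(G)^c\,|G|\log|G|\big)\quad\text{and}\quad
L(G)=O_\eps\big(s(G)^{\omega/2-1+\eps}\,|G|\log|G|\big).
$$
\end{thm}

The second bound sharpens Theorem~\ref{umans}, which is used in its proof. The first makes no use
of fast matrix multiplication and has the following consequences.

\begin{cor}\label{cor}
Let $G$ be a finite group.
\begin{enumerate}[(i)]
\item If every non-abelian composition factor of $G$ is of the form $\PSL_2(q)$, then
$L_1(G)=\Theta(|G|\log|G|)$. This applies to $\SL_2(q)$, $\GL_2(q)$ and $\GL_2(\mZ/N\mZ)$.
\item If every composition factor of $G$ is cyclic, alternating, sporadic or of the form
$\PSL_2(q)$, then $L_1(G)=O(|G|\log^{O(1)}|G|)$.
\item If $G$ is a permutation group of degree $n$, then $L_1(G)\le n^{O(1)}|G|$.
\item Let $Q\ge2$. If the composition factors of $G$ of Lie type, other than the groups
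$\PSL_2(q)$, are defined over fields with at most $Q$ elements, then
$L_1(G)\le 2^{O(\sqrt{\log Q\,\log|G|})}\,|G|$.
\end{enumerate}
\end{cor}

By (iv), we have $L(G)=|G|^{1+o(1)}$ whenever $Q=|G|^{o(1)}$. We do not prove
Conjecture~\ref{conj} in full: for instance, we obtain nothing new for $E_8(q)$ as $q\to\infty$.
As is customary, the work of constructing a circuit for a given group is not counted.

The method comes from the paper~\cite{Evseev} of Evseev on characters of algebra groups. He
replaces a group with a character by a smaller pair of the same kind, using two operations called
\emph{contractions}, and continues until neither applies. The groups visited depend on the
character, so one follows a branching family of sections of $G$ in place of a single chain of
subgroups. We apply contractions to entire blocks of the group algebra and add a third type, after
which every block can be contracted to $\mC$. For solvable groups, the only dense matrices that the
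third type introduces normalise a Heisenberg group, and each of them can be applied by means of one
abelian Fourier transform.

\begin{remark}
Clifford theory, which underlies contractions, has long been used for Fourier transforms: see
\cite{Beth,Baum,HU} and, in particular, Rockmore's algorithms for abelian extensions and wreath
products~\cite{Rock1,Rock2}.
\end{remark}

Section~\ref{contractions} defines contractions. It ends with two technical statements,
Theorems~\ref{main} and~\ref{simple}, from which we deduce the results above. The algorithm that
proves Theorem~\ref{main} is given in Section~\ref{alg}, and this completes the solvable case.
Section~\ref{simplegroups} proves Theorem~\ref{simple}, using the classification of finite simple
groups for its last two parts. Section~\ref{examples} contains two examples.

\bigskip
\noindent\textbf{Notation.} Logarithms are to base $2$, and $\mT$ is the group of complex numbers
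of modulus $1$. Implied constants are absolute, except for a dependence on $\eps$ where shown. A
\emph{section} of a group is a quotient of a subgroup. Unless we say otherwise, the \emph{cost} of a
linear map is the least number of gates in a bounded circuit computing it. Permuting or copying
coordinates is free. If $P$ is a unitary $d\times d$ matrix with at most $k$ non-zero entries in
each column, then the map $x\mapsto xP$ on row vectors costs at most $kd$.

\section{Contractions}\label{contractions}

A \emph{twisted algebra} of a finite group $G$ is an associative algebra
$A=\bigoplus_{g\in G}\mC u_g$ with $u_1=1$ and $u_gu_h\in\mT u_{gh}$. It is a $C^*$-algebra in
which the $u_g$ are unitary. The elements of $\mT u_g$ are the \emph{monomials} of degree $g$. A
\emph{monomial basis} consists of one monomial of each degree and contains $1$. For $H\le G$ we
write $A_H=\bigoplus_{h\in H}\mC u_h$.

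A \emph{transform} of $A$ is a complete set $\Theta$ of inequivalent irreducible matrix
representations of $A$ that send monomials to unitary matrices. We identify $\Theta$ with the
$*$-isomorphism $A\to\bigoplus_{\theta\in\Theta}\Mat_{d_\theta}(\mC)$. Let $\ell(A)$ be the least
number $\ell$ such that, for every monomial basis, some transform has cost at most $\ell|G|$ with
respect to that basis. Thus $L_1(G)\le\ell(\mC G)|G|$, and $\ell(A)=0$ if $G=1$.

Let $M$ be a normal subgroup of $G$, put $B=A_M$, and let $\Theta$ be a transform of $B$.
Conjugation by monomials gives an action of $G/M$ on the primitive central idempotents of $B$, and
hence on $\Theta$. Fix $\theta\in\Theta$. Let $e$ be its idempotent, $d$ its degree and $T$ its
stabiliser in $G$. Choose representatives $x_1,\dots,x_r$ of the cosets $xT$ in $G$ and monomials
$w_i$ of degree $x_i$. The following lemma is a form of Clifford's theorems~\cite{Clifford}. We
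include the proof because the explicit maps are needed.

\begin{lem}\label{clifford}
The centraliser $A^\theta$ of $eB$ in $eAe$ is a twisted algebra of $T/M$, and
$eAe=eB\otimes A^\theta$. The maps
$$
\Phi_\theta:A\to\Mat_r(eAe)\cong\Mat_{rd}(A^\theta),\qquad
a\mapsto(e\,w_i^{-1}a\,w_j\,e)_{i,j},
$$
taken for one $\theta$ in each orbit, together form a $*$-isomorphism from $A$ onto the direct sum
of their targets.
\end{lem}

\begin{proof}
We have $eu_ge=0$ for $g\notin T$, and $e$ is central in $A_T$. Hence $eAe=eA_T$. We identify $eB$
with $\Mat_d(\mC)$ by means of $\theta$. For $t\in T$, conjugation by $u_t$ is a $*$-automorphism of
$eB$, so it agrees with conjugation by a unitary element $R_t$ of $eB$. Then $v_t=R_t^{-1}u_t$
centralises $eB$. Let $t$ run over a transversal of $M$ in $T$ containing $1$, and take $R_1=e$.
Then $eA_T=\bigoplus_t eB\,v_t$, whence $A^\theta=\bigoplus_t\mC v_t$. The $v_t$ are unitary in
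$eAe$, and $v_tv_{t'}$ lies in the summand belonging to $tt'M$. This proves the first assertion.

The idempotents $w_iew_i^{-1}$ are orthogonal, and their sum $f$ is central in $A$. So the elements
$w_iew_j^{-1}$ are matrix units in $fA$, and $\Phi_\theta$ restricts to a $*$-isomorphism from $fA$
onto $\Mat_r(eAe)$. Finally, $A$ is the direct sum of the ideals $fA$ over all orbits.
\end{proof}

We call $(T/M,A^\theta)$ the \emph{contraction} of $(G,A)$ at $\theta$, and distinguish three types.
\begin{enumerate}
\item[\textbf{A}] $d=1$ and $T=G$. The group is replaced by a quotient.
\item[\textbf{B}] $d=1$ and $T\ne G$. The group is replaced by a quotient of a proper subgroup.
\item[\textbf{C}] $d>1$. A matrix factor $\Mat_d(\mC)$ is split off as well.
\end{enumerate}
The first two correspond to the two types in~\cite{Evseev}; see Section~\ref{examples}. To carry out
the third, one has to multiply by matrices such as the $R_t$. The next definition measures this
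work. By a \emph{symmetry} of a twisted algebra we mean an automorphism that permutes its monomials.
A symmetry induces an automorphism of the underlying group.

\begin{defi}\label{good}
Let $\Theta$ be a transform of a twisted algebra $B$ of a group $M$. An \emph{intertwiner at}
$\theta\in\Theta$ is a unitary matrix $P$ such that, for some symmetry $\phi$ of $B$ and some
$\theta'\in\Theta$,
$$
\theta(\phi(y))=P\,\theta'(y)\,P^{-1}\qquad\text{for all }y\in B.
$$
Let $m(\theta)$ be the largest cost of a map $X\mapsto XP$ on $\Mat_{d_\theta}(\mC)$, where $P$ is
an intertwiner at $\theta$. We call $\Theta$ \emph{$b$-good} if
\begin{enumerate}[(i)]
\item the cost of $\Theta$ is at most $b|M|$ with respect to every monomial basis;
\item $\sum_{\theta\in\Theta}m(\theta)\le b|M|$.
\end{enumerate}
\end{defi}

By Schur's lemma, $\theta$ and $\phi$ determine $P$ up to a scalar. The map $X\mapsto P^{-1}X$ has
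the same cost as $X\mapsto XP$: as $P^{-1}X=(X^*P)^*$, it is enough to conjugate the constants of a
circuit and to relabel its inputs and outputs.

For a non-abelian simple group $S$, let $\gamma(S)$ be the least $\gamma$ such that every twisted
algebra of $S$ has a $(\gamma\log|S|)$-good transform. Let $\ell'(A)$ and $\gamma'(S)$ be defined
like $\ell(A)$ and $\gamma(S)$, but with arbitrary linear circuits in place of bounded ones.

\begin{thm}\label{main}
Let $A$ be a twisted algebra of a finite group $G$, and let $\gamma\ge30$. If $\gamma(S)\le\gamma$
for every non-abelian simple section $S$ of $G$, then $\ell(A)\le3(\gamma+1)\log|G|$. The same is
true with $\gamma'(S)$ and $\ell'(A)$ in place of $\gamma(S)$ and $\ell(A)$.
\end{thm}

\begin{thm}\label{simple}
Let $S$ be a non-abelian finite simple group. Then
\begin{enumerate}[(i)]
\item $\gamma(S)=O(1)$ if $S=\PSL_2(q)$;
\item $\gamma(S)\le P(S)^{O(1)}$;
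\item $\gamma'(S)=O_\eps(|S|^{\omega/2-1+\eps})$ for every $\eps>0$.
\end{enumerate}
\end{thm}

\begin{proof}[Deduction of Theorem~\ref{solv}]
The upper bound is Theorem~\ref{main} with $A=\mC G$ and $\gamma=30$. We recall the argument for the
lower bound. By Morgenstern~\cite{Morg}, a bounded circuit for an invertible matrix $D$ has at least
$\log|\det D|$ gates. A change of basis in a representation acts on $\Mat_{d_\theta}(\mC)$ with
determinant $1$, so in computing $|\det D|$ for a Fourier transform $D$ we may take the
representations to be unitary. The rows of $D$ are then orthogonal, and those belonging to $\theta$
have length $(|G|/d_\theta)^{1/2}\ge|G|^{1/4}$. Hence $|\det D|\ge|G|^{|G|/4}$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{general} and Corollary~\ref{cor}]
A non-abelian simple section $S$ of a permutation group of degree $n$ satisfies $P(S)\le n$. Indeed,
let $H$ be a subgroup of least order that maps onto $S$. The stabiliser in $H$ of a point moved by
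$H$ maps onto a proper subgroup of index at most $n$.

Every non-abelian simple section $S$ of $G$ is a section of a composition factor $S_0$ of $G$. So
$|S|\le|S_0|$ and $P(S)\le P(S_0)$. If $S_0=\PSL_2(q)$, then $S$ is again of this form, by Dickson's
list of subgroups and the isomorphism $A_5\cong\PSL_2(5)$. Theorem~\ref{general} now follows from
Theorems~\ref{main} and~\ref{simple}.

In parts (i), (ii) and (iii) of the corollary we have $\mu(G)=1$, $\mu(G)=O(\log|G|)$ and
$\mu(G)\le n$ respectively. For (iv), a simple group of Lie type of rank $n$ over $\mF_q$ has order
at least $q^{n^2/2}$ and has a proper parabolic subgroup of index $q^{O(n)}$. Therefore
$\log\mu(G)=O(\sqrt{\log Q\,\log|G|})$.
\end{proof}

\section{The general algorithm}\label{alg}

We keep the notation of Lemma~\ref{clifford}. The subgroups, orbits and matrices that occur below
depend only on $A$ and its basis, and are built into the circuit.

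For each orbit representative $\theta$, let $\theta_i\in\Theta$ be the representation with
idempotent $w_iew_i^{-1}$. Choose a unitary matrix $Q_i$ such that
$$
\theta_i(w_i\,y\,w_i^{-1})=Q_i\,\theta(y)\,Q_i^{-1}\qquad(y\in B).
$$
Let $g$ run over a transversal of $M$ in $G$. Given $i$ and $g$, there is exactly one $j$ with
$x_i^{-1}gx_j\in T$. Let $t$ be the chosen representative of $x_i^{-1}gx_jM$. For fixed $i$, the map
$g\mapsto(j,t)$ is a bijection onto the set of all such pairs. We can write
$$
e\,w_i^{-1}u_gw_j=R_{i,g}\,v_t,
$$
where $R_{i,g}\in eB=\Mat_d(\mC)$ is unitary. Both $Q_i$ and $Q_iR_{i,g}$ are intertwiners at
$\theta_i$: the corresponding symmetries are conjugation by $w_i$ and by $u_gw_j$.

\begin{center}\textbf{Function} \emph{Transform}\end{center}
\nopagebreak
\noindent\emph{Input:} the coordinates of an element $a\in A$ in a monomial basis $(u_g)$.

\noindent\emph{Output:} the image of $a$ under a transform of $A$.

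\smallskip
If $G=1$, \textbf{return} $a$. Otherwise let $M$ be a minimal normal subgroup of $G$ and proceed as
follows.
\begin{enumerate}
\item Write $a=\sum_g b_gu_g$, with $g$ in the transversal and $b_g\in B$. Apply $\Theta$ to each
$b_g$.
\item For each orbit and all $i$ and $g$, compute
$$
Y_{i,j,t}=Q_i^{-1}\,\theta_i(b_g)\,Q_iR_{i,g}.
$$
\item For each orbit and all $i$ and $j$, regard $\sum_tY_{i,j,t}v_t$ as a $d\times d$ matrix over
$A^\theta$. Run \emph{Transform} for $A^\theta$, with the basis $(v_t)$, on each entry, and
\textbf{return} the results.
\end{enumerate}

\begin{lem}\label{step}
If $\Theta$ is $b$-good, then $\ell(A)\le3b+\max_\theta\ell(A^\theta)$.
\end{lem}

\begin{proof}
The $(i,j)$ entry of $\Phi_\theta(b_gu_g)$ equals $(e\,w_i^{-1}b_gw_i)(e\,w_i^{-1}u_gw_j\,e)$. The
first factor is $Q_i^{-1}\theta_i(b_g)Q_i$. The second is $R_{i,g}v_t$ if $x_i^{-1}gx_j\in T$, and is
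zero otherwise. Thus Step~2 produces the coordinates of $\Phi_\theta(a)$. Step~3 applies one
transform of $A^\theta$ to every entry of a matrix over $A^\theta$, which is a $*$-isomorphism onto
a direct sum of matrix algebras. By Lemma~\ref{clifford}, the composite is a transform of $A$.

The input lists the coordinates of $b_g$ in the monomial basis $(u_{hg}u_g^{-1})_{h\in M}$ of $B$,
so Step~1 costs at most $|G:M|\,b|M|=b|G|$. Each member of $\Theta$ occurs exactly once as some
$\theta_i$, so Step~2 costs at most $2|G:M|\sum_{\theta\in\Theta}m(\theta)\le2b|G|$. Step~3 costs at
most $\sum r^2d^2\,|T:M|\,\ell(A^\theta)$, the sum being over orbits, and
$$
\sum r^2d^2\,|T:M|=|G:M|\sum rd^2=|G|.\qedhere
$$
\end{proof}

It remains to find a good transform of $A_M$. We begin with the abelian fast Fourier transform in
Bluestein's form~\cite{Blue}, checking that bounded circuits suffice.

\begin{lem}\label{fft}
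Multiplication by the character table of an abelian group of order $n$ costs at most $30\,n\log n$.
\end{lem}

\begin{proof}
The bound passes to tensor products, so we may suppose that the group is cyclic and $n\ge2$. Let
$\xi=e^{\pi i/n}$. The identity $\xi^{2jk}=\xi^{j^2}\xi^{-(j-k)^2}\xi^{k^2}$ expresses the table as
a Toeplitz matrix between two unitary diagonal matrices. Embed the Toeplitz matrix in a circulant of
size $N$ with entries of modulus at most $1$, where $N$ is a power of $2$ and $2n\le N<4n$. This
circulant equals $\bar F\Delta F$, where $F$ is the character table of $\mZ/N\mZ$ and $\Delta$ is
diagonal with entries of modulus at most $1$. The radix-two algorithm computes $F$ with $N\log N$
bounded gates. The total is at most $2n+N+2N\log N\le22n+8n\log n$.
\end{proof}

Let $p$ be a prime, $\zeta=e^{2\pi i/p}$, and let $V$ and $V'$ be two copies of $\mF_p^n$. On the
space with orthonormal basis $(\mathbf e_z)_{z\in V}$ define
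$$
\tau_x\mathbf e_z=\mathbf e_{z+x},\qquad
\delta_y\mathbf e_z=\zeta^{y\cdot z}\mathbf e_z\qquad(x\in V,\ y\in V').
$$
The matrices $\alpha\tau_x\delta_y$ with $\alpha\in\mT$ form the Heisenberg group $\mathcal E$. The
next lemma is a version of the Bruhat decomposition, familiar from the theory of the Weil
representation and of stabiliser circuits (see~\cite{MaR}). The proof we give includes $p=2$.

\begin{lem}\label{normaliser}
Every unitary matrix $P$ normalising $\mathcal E$ has the form $P_1F_kP_2$. Here $P_1$ and $P_2$ are
unitary monomial matrices, $0\le k\le n$, and $F_k$ is the unitary Fourier matrix of $\mF_p^k$ acting
on the first $k$ coordinates of $z$.
\end{lem}

\begin{proof}
The normaliser acts on $\mathcal E/\mT=V\oplus V'$ and preserves the commutator form
$y\cdot x'-y'\cdot x$. The $\delta_y$ span the diagonal matrices, so an element of the normaliser
that stabilises $V'$ is monomial. Let $W=P(V')$, a totally isotropic subspace of dimension $n$. It
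suffices to find $k$ and a unitary monomial matrix $P_1$ in the normaliser with $W=P_1F_k(V')$.

Let $V_0$ be the projection of $W$ to $V$, and $k=\dim V_0$. The permutation matrices coming from
$\GL(V)$ normalise $\mathcal E$, so we may assume that $V_0$ is spanned by the first $k$ coordinate
vectors. Let $V_0^\perp$ be its annihilator in $V'$. Then $W\cap V'$ lies in $V_0^\perp$ and has
dimension $n-k$, so it equals $V_0^\perp$. Hence
$$
W=\{(x,\Sigma x+y):\ x\in V_0,\ y\in V_0^\perp\}
$$
for a $k\times k$ matrix $\Sigma$, which we extend by zeros. As $W$ is isotropic, $\Sigma$ is
symmetric. A symmetric $2$-cocycle of an abelian group with values in the divisible group $\mT$ is a
coboundary, so there is a function $\eta:V\to\mT$ with
$\eta(z+x)=\eta(z)\eta(x)\zeta^{z\cdot\Sigma x}$. The diagonal matrix $P_1$ with entries $\eta(z)$
commutes with each $\delta_y$, and $P_1\tau_xP_1^{-1}=\eta(x)\tau_x\delta_{\Sigma x}$. Since $F_k$
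normalises $\mathcal E$ and $F_k(V')=V_0\oplus V_0^\perp$, we obtain $P_1F_k(V')=W$.
\end{proof}

\begin{prop}\label{abelian}
Every twisted algebra $B$ of an elementary abelian $p$-group $M\ne1$ has a $(31\log|M|)$-good
transform.
\end{prop}

\begin{proof}
Commutators of monomials define an alternating form on $M$. Write $M=R\oplus V\oplus V'$, where $R$
is the radical and $V,V'\cong\mF_p^n$ are totally isotropic and dual to each other. Lift a basis of
$R$ and dual bases of $V$ and $V'$ to monomials whose $p$th powers are $1$. Taking products, we obtain
monomials $u_h$, $u_x$, $u_y$, multiplicative in $h\in R$, $x\in V$, $y\in V'$ respectively, such that
the $u_h$ are central and $u_yu_x=\zeta^{x\cdot y}u_xu_y$. For each character $\lambda$ of $R$, the
rule $\theta_\lambda(u_hu_xu_y)=\lambda(h)\tau_x\delta_y$ defines a representation of degree $d=p^n$.
If $a=\sum a(h,x,y)u_hu_xu_y$, then
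$$
\theta_\lambda(a)_{z+x,\,z}=\sum_{h,y}a(h,x,y)\,\lambda(h)\,\zeta^{y\cdot z}.
$$
For each $x$ this is a Fourier transform on the abelian group $R\oplus V'$. In particular, the map
$a\mapsto(\theta_\lambda(a))_\lambda$ is bijective, so the $\theta_\lambda$ form a transform. A change
of monomial basis costs at most $|M|$. By Lemma~\ref{fft}, the transform costs at most
$|M|+30|M|\log|M|$ in any monomial basis.

Each $\theta_\lambda$ maps the set of monomials onto $\mathcal E$, so every intertwiner $P$ normalises
$\mathcal E$. Factorise $P$ by Lemma~\ref{normaliser}, and absorb the scalar $p^{-k/2}$ of $F_k$ into
$P_1$. Multiplying a row by $P$ then costs at most $2d+30\,d\log d$. As $d^2\le|M|$, we obtain
$m(\theta_\lambda)\le17\,d^2\log|M|$. Summing over $\lambda$ gives condition (ii) of
Definition~\ref{good}.
\end{proof}

\begin{prop}\label{power}
Let $M\cong S^k$ be a minimal normal subgroup of $G$, where $S$ is non-abelian and simple. If every
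twisted algebra of $S$ has a $b$-good transform, then $A_M$ has a $(kb+1)$-good transform.
\end{prop}

\begin{proof}
Let $B_1,\dots,B_k$ be the subalgebras belonging to the simple factors of $M$. The commutator of
monomials from two different factors is a scalar, and is multiplicative in each argument. It is
therefore $1$, because $S$ is perfect. As $G$ permutes the factors transitively, conjugation by
monomials identifies each $B_i$ with $B_1$. Thus $A_M=B_1^{\otimes k}$.

Let $\Theta$ be a $b$-good transform of $B_1$. Applying it to one tensor factor at a time, after a
change of monomial basis, computes $\Theta^{\otimes k}$ at cost at most $(kb+1)|M|$. Every
automorphism of $M$ permutes the simple factors. So a symmetry of $A_M$ is a tensor product of
symmetries of $B_1$, composed with a permutation of the factors. Consequently an intertwiner at
$\theta_1\otimes\dots\otimes\theta_k$ has the form $(P_1\otimes\dots\otimes P_k)\Pi$, where $P_i$ is
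an intertwiner at $\theta_i$ and $\Pi$ is a permutation matrix. This gives
$$
m(\theta_1\otimes\dots\otimes\theta_k)\le\sum_{i=1}^k m(\theta_i)\prod_{j\ne i}d_{\theta_j}^2 .
$$
The sum of the right-hand side over all $(\theta_1,\dots,\theta_k)$ is at most $kb|M|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $|G|$, the case $G=1$ being trivial. Let $M$ be a minimal normal subgroup. By
Propositions~\ref{abelian} and~\ref{power}, $A_M$ has a $((\gamma+1)\log|M|)$-good transform. Each
$T/M$ is a section of $G$ of order at most $|G:M|$, so the inductive hypothesis applies to each
$A^\theta$. By Lemma~\ref{step},
$$
\ell(A)\le3(\gamma+1)\log|M|+3(\gamma+1)\log|G:M|=3(\gamma+1)\log|G|.
$$
All the arguments of this section apply unchanged to arbitrary linear circuits, which gives the
assertion about $\ell'(A)$.
\end{proof}

\section{Simple groups}\label{simplegroups}

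We now prove Theorem~\ref{simple}. Let $B$ be a twisted algebra of a non-abelian simple group $S$.
Direct evaluation shows that every transform of $B$ is $|S|$-good. In particular, we may disregard
finitely many groups $S$.

The monomials of $B$ form a central extension of $S$, and so receive a homomorphism from the Schur
cover $\tilde S$ compatible with the projections to $S$. The irreducible representations of $B$ are
thereby identified with those of $\tilde S$ having a certain central character. To compute a transform
of $B$, one can rescale the input, extend it by zero from a transversal to $\tilde S$, apply a Fourier
transform on $\tilde S$ and discard the unwanted blocks.

\begin{proof}[Proof of Theorem~\ref{simple}(i)]
We may assume that $q>9$, so that $\tilde S=\SL_2(q)$. We use the following standard models
(see~\cite{Bump}, Section~4.1). Let $E$ be $\mF_q\times\mF_q$ or $\mF_{q^2}$, and put $\kappa=1$ or
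$\kappa=-1$ accordingly. Write $x\mapsto\bar x$, $\Nm$ and $\tr$ for the involution, norm and trace of
$E$, and fix a non-trivial additive character $\psi$ of $\mF_q$. Put
$$
n(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad
h(\beta)=\begin{pmatrix}\beta&0\\0&\beta^{-1}\end{pmatrix},\qquad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
The Weil representation of $\SL_2(q)$ on functions $f:E\to\mC$ is the unitary representation given by
\begin{gather*}
(n(\alpha)f)(x)=\psi(\alpha\Nm x)f(x),\qquad (h(\beta)f)(x)=f(\beta x),\\
(wf)(x)=\kappa q^{-1}\sum_{y\in E}\psi(\tr\bar xy)f(y).
\end{gather*}
The cyclic group $C=\{z\in E:\Nm z=1\}$ has order $q-\kappa$ and acts freely on $E\setminus\{0\}$. Let
$\mathcal R$ be a set of representatives of its $q+\kappa$ orbits there. For a character $\nu$ of $C$,
the functions satisfying $f(zx)=\nu(z)f(x)$ form a subrepresentation $W_{E,\nu}$. If $\nu^2\ne1$, then
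$W_{E,\nu}$ is irreducible of degree $q+\kappa$. We call such representations \emph{generic}, and use the
values on $\mathcal R$ as coordinates in them. Every other irreducible representation has degree $1$,
$q$ or $(q\pm1)/2$ and occurs in one of the at most four spaces $W_{E,\nu}$ with $\nu^2=1$.

\smallskip
\noindent\textbf{Step 1: the transform.} Let $a=\sum a(g)g$ act with kernel $K_a$, so that
$(af)(x)=\sum_yK_a(x,y)f(y)$. We first compute $K_a(x,y)$ for $x\in\mathcal R\cup\{0\}$ and $y\in E$.
An upper triangular element has one non-zero kernel entry in each row, so all these elements together
contribute a cost of $O(q^3)$. Every other element is uniquely of the form
$g=n(\alpha)h(\beta)w\,n(\alpha')$, and
$$
K_g(x,y)=\kappa q^{-1}\,\psi\big(\alpha\Nm x+\beta\tr\bar xy+\alpha'\Nm y\big).
$$
Regard $a(g)$ as a function of $(\alpha,\beta,\alpha')\in\mF_q^3$ that vanishes for $\beta=0$, and let
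$\hat a$ be its Fourier transform on the additive group $\mF_q^3$. These elements then contribute
$$
\kappa q^{-1}\,\hat a(\Nm x,\ \tr\bar xy,\ \Nm y)
$$
to $K_a(x,y)$. By Lemma~\ref{fft}, the $O(q^3)$ required entries cost $O(q^3\log q)$ in all.

For $x,y\in\mathcal R$, the $(x,y)$ entry of the matrix of $a$ on $W_{E,\nu}$ is
$\sum_{z\in C}K_a(x,zy)\nu(z)$. These entries are obtained for all $\nu$ by $O(q^2)$ Fourier transforms
on $C$, again at cost $O(q^3\log q)$. For $\nu=1$ there is an extra row and column, indexed by $0$. In the
orthonormal basis given by the orbits, their entries are $K_a(0,0)$, $|C|^{1/2}K_a(x,0)$ and
$|C|^{1/2}K_a(0,y)$, each of which costs $O(\log q)$ by repeated doubling. Finally, we decompose the spaces
with $\nu^2=1$ by unitary changes of basis, at cost $O(q^3)$. Keeping one representation from each relevant
class gives a transform $\Theta$ of $B$ of cost $O(q^3\log q)$.

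\smallskip
\noindent\textbf{Step 2: the intertwiners.} The bound $m(\theta)\le d_\theta^3$ shows that the non-generic
representations contribute $O(q^3)$ to $\sum m(\theta)$. Symmetries preserve degrees, and hence permute the
classes of generic representations. There are $O(q)$ of these, so it suffices to show that an intertwiner
between generic members of $\Theta$ can be applied to a row at cost $O(q\log q)$.

Let $U$ be the Sylow subgroup of $S$ formed by the $n(\alpha)$. By Sylow's theorem and the Bruhat
decomposition, every symmetry is a product of at most two symmetries preserving $B_U$ and at most one
conjugation by $w$. In a generic representation, $B_U$ acts diagonally, and each of its characters occurs at
most twice. So an intertwiner for a symmetry preserving $B_U$ has at most two non-zero entries in each column.

It remains to treat $\theta(w)$. The cyclic group $H=\{h(\beta)\}$ acts monomially. It has at most four orbits
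on the coordinate lines: at most two with non-zero norm and at most two with norm zero. On each orbit a
generator of $H$ acts as a weighted cyclic permutation. This has distinct eigenvalues and is diagonalised by
the product of a unitary monomial matrix and a unitary cyclic Fourier matrix. The resulting change of basis and
its inverse cost $O(q\log q)$. In the new basis, $H$ is diagonal with multiplicities at most four. As $w$
normalises $H$, its matrix in that basis has at most four non-zero entries in each column.
\end{proof}

For part (ii) we use separation of variables, following Clausen~\cite{Clausen} and Maslen and
Rockmore~\cite{MR}. We need a version that allows twisted algebras and outer automorphisms.

\begin{lem}\label{chain}
Let $1=H_0\le H_1\le\dots\le H_n=S$ be a chain with $|H_i:H_{i-1}|\le I$ for all $i$. Call an element of $S$
\emph{local} if it normalises $H_i$ for all but at most two values of $i$. Suppose that
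\begin{enumerate}[(i)]
\item for each $i$, every element of $H_i$ is a product of at most $J$ local elements lying in $H_i$;
\item every automorphism of $S$ is the product of an inner automorphism and an automorphism that maps each
$H_i$ to itself.
\end{enumerate}
Then $B$ has an $O(n^2JI^4)$-good transform.
\end{lem}

\begin{proof}
An \emph{adapted system} for a chain is a family of transforms $\Theta_i$ of the $B_{H_i}$ such that each
member of $\Theta_i$ restricts to a block diagonal sum of members of $\Theta_{i-1}$. Such systems exist, and a
system adapted to a chain is adapted to any subchain.

Suppose that $\theta\in\Theta_n$ and $\theta'\in\Theta'_n$ belong to two adapted systems, and that
$\theta=P\theta'P^{-1}$ with $P$ unitary. We claim that $x\mapsto xP$ costs at most $nId_\theta$. Restrict to
$B_{H_{n-1}}$ and apply Schur's lemma. Up to permutations of rows and columns,
$$
P=\bigoplus_{\sigma\in\Theta_{n-1}}C_\sigma\otimes P_\sigma,
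$$
where $P_\sigma$ is a unitary equivalence between $\sigma$ and a member of $\Theta'_{n-1}$, and $C_\sigma$ is
unitary of size equal to the multiplicity $k_\sigma$ of $\sigma$ in $\theta$. If $k_\sigma>0$, then Frobenius
reciprocity gives $k_\sigma d_\sigma\le d_\theta\le Id_\sigma$. Hence $\bigoplus C_\sigma\otimes1$ costs at most
$Id_\theta$. The claim follows by induction on $n$; for $n=1$ we can take $P_\sigma=1$.

Now fix an adapted system. If $h\in H_i$ is local, then the terms of $H_0\le\dots\le H_i$ normalised by $h$ form
a chain from $1$ to $H_i$ with indices at most $I^3$. Composition with conjugation by $u_h$ turns our system
into a second system adapted to this chain. By the claim, multiplying a row by $\sigma(u_h)$ costs at most
$nI^3d_\sigma$ for $\sigma\in\Theta_i$. By (i), the cost is $O(nJI^3d_\sigma)$ for arbitrary $h\in H_i$. By (ii),
any symmetry of $B$ is conjugation by a monomial composed with a symmetry preserving every $B_{H_i}$, and the
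claim applies to the latter as well. Thus $m(\theta)=O(nJI^3d_\theta^2)$ for $\theta\in\Theta_n$.

Finally, write $a\in B_{H_i}$ as $\sum_ha_hu_h$, where $a_h\in B_{H_{i-1}}$ and $h$ runs over a transversal of
$H_{i-1}$ in $H_i$. Then $\sigma(a)=\sum_h\sigma(a_h)\sigma(u_h)$, and the blocks of $\sigma(a_h)$ are read off
from $\Theta_{i-1}(a_h)$. If $c_i|H_i|$ is the largest cost of $\Theta_i$ in a monomial basis, it follows that
$c_i\le c_{i-1}+O(nJI^4)$. Hence $c_n=O(n^2JI^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}(ii)]
We use the classification of finite simple groups. The facts about their structure and automorphisms can be
found in~\cite{Carter}, and the orders and lower bounds for $P(S)$ in~\cite{KL}, Chapter~5. The rank of a group
of Lie type means the rank of its $BN$-pair.

\smallskip
\noindent\textbf{Case 1:} $S=A_n$ with $n\ge7$, so that $P(S)=n$. Let $H_i$ be the alternating group on the first
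$i$ points. The $3$-cycles on $\{j,j+1,j+2\}$ lie in $H_{j+2}$ and centralise $H_{j-1}$, so they are local. Every
element of $H_i$ is a product of at most $n^2$ such cycles lying in $H_i$. The outer automorphism is represented
by the transposition $(1\,2)$, which normalises each $H_i$. Lemma~\ref{chain} applies with $I=n$ and $J=n^2$.

\smallskip
\noindent\textbf{Case 2:} $S$ is of Lie type over $\mF_q$, of rank at most $8$. Then $|S|\le q^{O(1)}$ and
$P(S)\ge q/2$. Hence $\gamma(S)\le|S|\le P(S)^{O(1)}$.

\smallskip
\noindent\textbf{Case 3:} $S$ is a classical group over $\mF_q$ of rank $n\ge9$. Then $P(S)\ge q^n$. Number the
nodes of its diagram consecutively, starting at the end with the double bond or the fork if there is one. Let
$X_j$ be generated by the root subgroups for the $j$th simple root and its negative. Put $H_i=1$ for $i<4$ and
$H_i=\langle X_1,\dots,X_i\rangle$ for $i\ge4$. In the latter case $H_i$ is a classical group of rank $i$ in the
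same family as $S$, so the order formulae allow us to take $I=q^{O(n)}$.

The group $X_j$ lies in $H_i$ for $i\ge\max(j,4)$ and centralises $H_i$ for $i\le\max(j-2,3)$. Its elements are
therefore local. By the Bruhat decomposition, an element of $H_i$ is a product of $O(n^2)$ root elements,
$O(n^2)$ representatives of simple reflections and one diagonal element from each $X_j$ with $j\le i$. Every root
subgroup of $H_i$ is conjugate to a simple one by a product of $O(n^2)$ such representatives. So we may take
$J=O(n^4)$.

Modulo inner automorphisms, every automorphism of $S$ is a product of diagonal, field and graph automorphisms.
Diagonal and field automorphisms preserve each $X_j$. The graph automorphism in type $D_n$ exchanges $X_1$ with
$X_2$ and preserves the others. In type $A_n$ we replace it by the inverse transpose map, which preserves each
$X_j$. Lemma~\ref{chain} now gives $\gamma(S)\le q^{O(n)}\le P(S)^{O(1)}$.
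\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}(iii)]
Here we use arbitrary linear circuits. Multiplication of a $d\times d$ matrix by a fixed one costs
$O_\eps(d^{\omega+\eps})$, and for any group $H$ we have
$\sum_\theta d_\theta^{\omega+\eps}\le|H|^{(\omega+\eps)/2}$. The Schur multiplier of $S$ has order $O(\log|S|)$
(see~\cite{KL}, Chapter~5). Apply Theorem~\ref{umans} to $\tilde S$, and change bases so that the representations
become unitary. This gives a transform of $B$ of cost $O_\eps(|S|^{\omega/2+\eps})$. The estimate for matrix
multiplication gives the same bound for $\sum m(\theta)$.
\end{proof}

\section{Examples}\label{examples}

We first recover the contractions of~\cite{Evseev}. Let $J$ be a finite-dimensional nilpotent algebra over
$\mF_q$, let $(Z,Y)$ be a good pair of subspaces in the sense of that paper, and put $C=C_J(Y)$. Contracting
$\mC[1+J]$ at a character $\lambda$ of the central subgroup $1+Z$ is of Type~A and gives a twisted algebra of
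$1+J/Z$. If $\lambda=1$, this is just deflation. If $\lambda\ne1$, take next $M=1+(Y+Z)/Z$. Its subalgebra has $q$
linear characters, which form one orbit with stabiliser $1+C/Z$. The resulting contraction is of Type~B and gives
the part of $\mC[1+C/Y]$ lying over $\lambda$, as in~\cite{Evseev}. More generally, in a supersolvable group every
minimal normal subgroup of every section has prime order. Only Types~A and~B then occur in \emph{Transform}, and
we recover Theorem~\ref{baum}.

The second example shows why Type~C is needed. Let $p$ be odd, let $N$ be extraspecial of order $p^3$ and exponent
$p$ with centre $Z$, and let $G=N\rtimes C$, where $C$ is a cyclic subgroup of order $p+1$ in $\SL_2(p)$. As $C$
acts irreducibly on $N/Z$, the group $G$ has no subgroup of index $p$. So its irreducible representations of
degree $p$ are not monomial.

\smallskip
\noindent\textbf{Step 1.} Take $M=Z$. Contractions of Type~A give $p$ twisted algebras of $G/Z$, one for each
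character $\lambda$ of $Z$. In each of them the next normal subgroup is $N/Z$.

\noindent\textbf{Step 2.} If $\lambda=1$, the subalgebra belonging to $N/Z$ is commutative. Its trivial character
leads to $\mC C$. The others form $p-1$ regular orbits under $C$, and contractions of Type~B give $p-1$
representations of degree $p+1$.

\noindent\textbf{Step 3.} If $\lambda\ne1$, that subalgebra is $\Mat_p(\mC)$, and only Type~C is available. It
leaves a twisted algebra of the cyclic group $C$ and gives $p+1$ representations of degree $p$.

\smallskip
The last step involves $p^2-1$ products of $p\times p$ matrices in all. General matrix multiplication would spend
$O_\eps(p^{2+\omega+\eps})$ operations on them. Lemma~\ref{normaliser} reduces this to
$O(p^4\log p)=O(|G|\log|G|)$.

\begin{thebibliography}{99}

\bibitem{Baum} U.~Baum, Existence and efficient construction of fast Fourier transforms on supersolvable groups,
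Comput.\ Complexity 1 (1991) 235--256.

\bibitem{BC} U.~Baum, M.~Clausen, Some lower and upper complexity bounds for generalized Fourier transforms and
their inverses, SIAM J.\ Comput.\ 20 (1991) 451--459.

\bibitem{Beth} T.~Beth, On the computational complexity of the general discrete Fourier transform, Theoret.\
Comput.\ Sci.\ 51 (1987) 331--339.

\bibitem{Blue} L.I.~Bluestein, A linear filtering approach to the computation of discrete Fourier transform, IEEE
Trans.\ Audio Electroacoust.\ 18 (1970) 451--455.

\bibitem{Bump} D.~Bump, Automorphic forms and representations, Cambridge University Press, 1997.

\bibitem{BCS} P.~B\"urgisser, M.~Clausen, M.A.~Shokrollahi, Algebraic complexity theory, Springer, 1997.

\bibitem{Carter} R.W.~Carter, Simple groups of Lie type, Wiley, 1972.

\bibitem{Clausen} M.~Clausen, Fast generalized Fourier transforms, Theoret.\ Comput.\ Sci.\ 67 (1989) 55--63.

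\bibitem{Clifford} A.H.~Clifford, Representations induced in an invariant subgroup, Ann.\ of Math.\ 38 (1937)
533--550.

\bibitem{Evseev} A.~Evseev, Reduction for characters of finite algebra groups, J.\ Algebra 325 (2011) 321--351;
arXiv:1005.5111.

\bibitem{HU} C.C.-Y.~Hsu, C.~Umans, A new algorithm for fast generalized DFTs, ACM Trans.\ Algorithms 16~(1) (2020).

\bibitem{KL} P.~Kleidman, M.~Liebeck, The subgroup structure of the finite classical groups, Cambridge University
Press, 1990.

\bibitem{LR} J.D.~Lafferty, D.~Rockmore, Fast Fourier analysis for $\SL_2$ over a finite field and related
numerical experiments, Experiment.\ Math.\ 1 (1992) 115--139.

\bibitem{MRsurvey} D.K.~Maslen, D.N.~Rockmore, Generalized FFTs: a survey of some recent results, in: Groups and
computation II, DIMACS Ser.\ 28, Amer.\ Math.\ Soc., 1997, 183--237.

\bibitem{MR} D.K.~Maslen, D.N.~Rockmore, Separation of variables and the computation of Fourier transforms on finite
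groups, I, J.\ Amer.\ Math.\ Soc.\ 10 (1997) 169--214.

\bibitem{MaR} D.~Maslov, M.~Roetteler, Shorter stabilizer circuits via Bruhat decomposition and quantum circuit
transformations, IEEE Trans.\ Inform.\ Theory 64 (2018) 4729--4738.

\bibitem{Morg} J.~Morgenstern, Note on a lower bound of the linear complexity of the fast Fourier transform,
J.\ ACM 20 (1973) 305--306.

\bibitem{Rock1} D.~Rockmore, Fast Fourier analysis for abelian group extensions, Adv.\ in Appl.\ Math.\ 11 (1990)
164--204.

\bibitem{Rock2} D.~Rockmore, Fast Fourier transforms for wreath products, Appl.\ Comput.\ Harmon.\ Anal.\ 2 (1995)
279--292.

\bibitem{Umans} C.~Umans, Fast generalized DFTs for all finite groups, in: Proc.\ 60th IEEE Symposium on Foundations
of Computer Science, 2019, 793--805.

\end{thebibliography}
\end{document}
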